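\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mH}{\mathbb H}
\newcommand{\mL}{\mathbb L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}

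\title{Derivation of the Landau--Lifshitz--Bloch equation\\ from atomistic spin dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Landau--Lifshitz--Bloch (LLB) equation is the standard continuum model of a ferromagnet close to its Curie temperature. Its derivation from the motion of atomic spins rests on uncontrolled approximations. We prove that it is the scaling limit of the classical Heisenberg ferromagnet with Kac interaction under stochastic Landau--Lifshitz--Gilbert dynamics. In dimensions one to three, on both sides of the Curie temperature, for large data and for all times, every limit point of the magnetization is a weak solution of the LLB equation. Up to logarithms, the result covers the whole range of scales allowed by the Ginzburg criterion, once the Curie temperature is corrected by an explicit shift. We also find the exponential cost of every smooth deviation from the equation. It is that of an additive space-time white noise.

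{\bf Key words}: Landau--Lifshitz--Bloch, Heisenberg model, Kac interaction, scaling limit, large deviations

{\bf AMS subject classifications}: 82D40, 82C22, 60K35, 35K59
\end{abstract}

\section{Introduction}
On the atomic scale a ferromagnet at temperature $T$ is modelled by unit vectors $\sigma_x\in\mathbb S^2$ attached to the sites of a lattice. They obey the stochastic Landau--Lifshitz--Gilbert equations
\begin{equation}\label{eq:sLLG}
d\sigma_x=\sigma_x\times h_x\,d\tau-\lambda\,\sigma_x\times(\sigma_x\times h_x)\,d\tau+\sqrt{2\lambda T}\,\sigma_x\times\circ\,d\beta_x,
\qquad h_x=\sum_yJ_{x-y}\sigma_y .
\end{equation}
Here $J$ is the exchange interaction, $\lambda>0$ is the damping, and the $\beta_x$ are independent Brownian motions in $\R^3$.

Garanin \cite{Gar} replaced $h_x$ by its mean and closed the hierarchy of moments of \eqref{eq:sLLG} by an ansatz for the law of one spin. This led him to the Landau--Lifshitz--Bloch (LLB) equation for the polarization $\mathbf m$, which is now widely used to model heat-assisted recording and laser-induced demagnetization. Its longitudinal and transverse damping parameters agree at and above the Curie temperature $T_c$, and for $T>T_c$ its restoring force is proportional to $(1+\frac35\frac{T}{T-T_c}|\mathbf m|^2)\mathbf m$. If $T=T_c(1+a\eps^2)$ and $\mathbf m=\eps u$ with $\eps$ small, then in suitable units the equation reads
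\begin{equation}\label{eq:LLB}
\frac{\partial u}{\partial t}=\kappa\Delta u+\gamma\,u\times\Delta u-\kappa\Bigl(a+\frac35|u|^2\Bigr)u,
\qquad \kappa,\gamma>0,\quad a\in\R .
\end{equation}

The analysis of \eqref{eq:LLB} began with Le \cite{Le}, who constructed global weak solutions for $a>0$. Strong solutions are studied in \cite{LST} and a stochastic version in \cite{BGL}. Recently Soenjaya \cite{Soe} analysed the equation that Garanin's closure gives before any expansion near equilibrium. All these works start from a continuum equation. The link with \eqref{eq:sLLG} has been examined by simulations \cite{CNCG} and by other closures \cite{TTN}, but we know of no proof that the spin system converges to the LLB equation. The form of the thermal noise in the LLB equation has also been debated \cite{GC,Evans}.

The closest rigorous results concern reversible dynamics of scalar spins with a long-range (Kac) interaction. At fixed temperature they converge to a nonlocal equation \cite{DOPT}, from which the Allen--Cahn equation follows by a second limit; see \cite{CY} for a recent version. At the edge of the critical region they converge to the dynamical $\Phi^4_d$ model \cite{BPRS,MW,GMW}. The proofs in dimensions two and three treat the nonlinearity as a perturbation of a stochastic heat equation. The term $u\times\Delta u$ is of top order, and in dimension three it is supercritical for that approach.

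In this paper we derive \eqref{eq:LLB}, including the constant $\frac35$, from \eqref{eq:sLLG} with a Kac interaction of range $R$. There is a single joint limit, it is global in time, and the initial law need only have bounded excess free energy. The limit points are weak solutions in the sense of \cite{Le}. The statement is thus of the type proved by Quastel and Yau \cite{QY} for lattice gases and Leray solutions.

In dimension three the Ginzburg criterion predicts a deterministic limit when $\eps^2\gg R^{-6}$, and we reach this threshold up to logarithms. In the part $\eps^2\ll R^{-3}$ of this range the mean field picture fails site by site: the thermal fluctuations of $h_x$ exceed the signal $\eps$, and the mean field value of $T_c$ is off by much more than $\eps^2$. The equation survives with a shifted $T_c$. At the level of large deviations we also recover the additive noise proposed in \cite{Evans}. We work with periodic boundary conditions, and we do not treat temperatures at a fixed distance from $T_c$ or nearest-neighbour interactions.

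The proof uses the Hubbard--Stratonovich field, given which the spins are independent, as in \cite{BB}. We split this field into a rough equilibrium part and a part of finite energy. Such splittings appear in the variational method of \cite{BG}. Ours comes from a transport inequality of \cite{BL,CE}, and its rough part is a sample of an interacting measure. The action of that measure is not convex, but it suffices that the action lie above its tangent planes at typical points. We prove this by a continuity argument, which combines Marton's route to concentration \cite{Mar} with an induction in the spirit of the spectral gap method \cite{LOTT}. The dynamical part follows the entropy method \cite{GPV,KL}. As in \cite{QY}, the fast part of a current is removed by approximately solving a Poisson equation.

Section~\ref{sec:main} describes the model and states Theorems~\ref{th:main} and~\ref{th:ld}. Section~\ref{sec:bounds} contains the uniform bounds, which do not involve time. In Section~\ref{sec:conv} we identify the drift and prove the theorems by compactness. Standard and quoted facts are gathered in the Appendix.

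\section{Notation and statement of the main results}\label{sec:main}
Let $d\in\{1,2,3\}$ and $D=\R^d/\Z^d$. We write $\mL^p$ and $\mH^s$ for the Lebesgue and Sobolev spaces of maps $D\to\R^3$. The lattice $\Lambda=(N^{-1}\Z/\Z)^d\subset D$ has $n=N^d$ sites. For functions on $\Lambda$ we put $\int f=n^{-1}\sum_xf_x$, and we use this measure to define $\ip{f,g}$, $\|f\|_p$, $f*g$ and $\hat f(k)=\int fe^{-ik\cdot x}$. Frequencies $k\in2\pi\Z^d/2\pi N\Z^d$ are represented by shortest vectors, and $[k]=1+|k|$. A \emph{test function} is an $\R^3$-valued trigonometric polynomial that does not depend on $N$. For large $N$, a fixed product of test functions has the same integral over $\Lambda$ as over $D$, so we use the same brackets on both.

Let $\eps=\eps_N\to0$. The range of the interaction is $R=\eps N$ lattice spacings. We assume that $J_x=J_{-x}\ge0$, that $\sum_xJ_x=1$, and that the operator $J:\sigma\mapsto h$ has the symbol $(1+\eps^2\omega(k))^{-1}$, where
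\begin{equation}\label{eq:J}
\begin{gathered}
c\,(|k|^2+\eps^2|k|^4)\le\omega(k)\le C|k|^C,\qquad \lim_{N\to\infty}\omega(k)=|k|^2\ \text{ for each }k,\\
|\omega(k)-\omega(k')|\le C\,\frac{1+\omega(k)}{[k]}\quad\text{if }|k-k'|=2\pi .
\end{gathered}
\end{equation}
Positive constants $c,C$ never depend on $N$. Examples are $J=(1-\eps^2\Delta_N/q)^{-q}$ with an integer $q\geq2$, where $\Delta_N$ is the finite difference Laplacian. For $d=3$ and $q=2$ this is a lattice form of Kac's exponential interaction.

The only restriction on $\eps$ and $N$ is
\begin{equation}\label{eq:Ginz}
\theta\,(\log N)^{p_0}\to0,\qquad\text{where}\quad\theta:=\frac1{n\eps^4}=\frac1{R^d\eps^{4-d}}
\end{equation}
and $p_0$ is a large absolute constant. We fix $a\in\R$ and $\kappa,\gamma,t_0>0$, and set
\begin{equation}\label{eq:Tc}
T_c=\frac13\Bigl(1-\frac1n\sum_{k\ne0}\frac1{\eps^2\omega(k)}\Bigr),\quad
T=T_c(1+a\eps^2),\quad \lambda=\frac{\kappa\eps}{2\gamma T},\quad \tau=\frac{\gamma t}{\eps^3}.
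\end{equation}
In the time $t$ the generator of \eqref{eq:sLLG} is
\[
\cL=\frac{\kappa}{2\eps^2}\,\cS+\frac{\gamma}{\eps^3}\,\mathcal A,\qquad
\cS=\sum_x\bigl(\Delta_x+T^{-1}h_x\cdot\nabla_x\bigr),\qquad
\mathcal A=\sum_x(\sigma_x\times h_x)\cdot\nabla_x,
\]
where $\nabla_x$ and $\Delta_x$ act on the sphere of $\sigma_x$. The Gibbs measure $\mu$ has density proportional to $\exp(\frac1{2T}\sum_x\sigma_x\cdot h_x)$. In $L^2(\mu)$ the operator $\cS$ is symmetric. The operator $\mathcal A$ is antisymmetric, since precession preserves volume and energy. We denote by $\PP_\rho$ the law on $[0,t_0]$ of the process with initial law $\rho$, and by $\Ent(\cdot|\cdot)$ the relative entropy.

The rescaled magnetization is
\[
u_N(t)=\frac1{\eps n}\sum_{x\in\Lambda}\sigma_x(t)\,\delta_x .
\]
We regard it as a Fourier series on $D$, and convergence means convergence of every coefficient. Paths lie in the Polish space $\cX$ of Fourier series whose coefficients are continuous on $[0,t_0]$, with uniform convergence of every coefficient. For $v\in\mH^1$ and a test function $\phi$ let
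\begin{gather*}
\cR^0_\phi(v)=-\ip{\nabla v,\nabla\phi}-\ip{(a+\tfrac35|v|^2)v,\phi},\qquad
\cR^1_\phi(v)=-\ip{v\times\nabla v,\nabla\phi},\\
\cR_\phi=\kappa\cR^0_\phi+\gamma\cR^1_\phi,\qquad
\cE(v)=\int_D\Bigl(\frac12|\nabla v|^2+\frac a2|v|^2+\frac3{20}|v|^4\Bigr)dx .
\end{gather*}
We put $\cE=\infty$ outside $\mH^1$.

\begin{definition}
A path $u\in\cX\cap L^\infty(0,t_0;\mH^1)\cap L^2(0,t_0;\mH^2)$ is a \emph{weak solution of \eqref{eq:LLB} with force} $g\in L^2(0,t_0;\mL^2)$ if, for all test functions $\phi$ and all $t\in[0,t_0]$,
\begin{equation}\label{eq:weak}
\ip{u(t),\phi}=\ip{u(0),\phi}+\int_0^t\bigl(\cR_\phi(u(s))+\ip{g(s),\phi}\bigr)\,ds .
\end{equation}
When no force is mentioned, $g=0$.
\end{definition}
For $g=0$ this is the periodic form of the definition in \cite{Le}, together with the regularity given by the energy estimates there.

\begin{theorem}\label{th:main}
Assume \eqref{eq:J}--\eqref{eq:Tc}, and let the initial laws $\rho_N$ satisfy
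\begin{equation}\label{eq:ent}
\sup_N\ \theta\Ent(\rho_N|\mu)<\infty .
\end{equation}
\begin{enumerate}
\item[(a)] The laws of $u_N$ are tight in $\cX$, and every limit point is concentrated on weak solutions of \eqref{eq:LLB}.
\item[(b)] For every $u_0\in\mH^1$ there are laws satisfying \eqref{eq:ent} under which $u_N(0)\to u_0$ in probability.
\item[(c)] Let $v$ be a weak solution, and if $d=3$ assume that $v\in L^4(0,t_0;\mH^2)$. If $u_N(0)\to v(0)$ in probability, then $u_N\to v$ in $\cX$ in probability.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{th:ld}
Assume \eqref{eq:J}--\eqref{eq:Tc}.
\begin{enumerate}
\item[(a)] Under $\mu$ the laws of $u_N(0)$ are tight. Every limit point is concentrated on constant functions with $|u|^2=\frac53\max(-a,0)$.
\item[(b)] Let $v:[0,t_0]\times D\to\R^3$ be smooth, and let $g$ be the force with which it solves \eqref{eq:LLB}. Then
\[
\lim_{\delta\to0}\ \limsup_{N\to\infty}\ \theta\log\PP_\mu\bigl(\operatorname{dist}_{\cX}(u_N,v)<\delta\bigr)=-I(v),
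\]
and the same holds with $\liminf$, where
\[
I(v)=3\bigl(\cE(v(0))-\min\cE\bigr)+\frac3{4\kappa}\int_0^{t_0}\|g(t)\|_{\mL^2}^2\,dt .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{th:ld}(a) shows that $T_c$ locates the onset of magnetization with an error $o(\eps^2)$. The last term of $I$ is the Freidlin--Wentzell action of \eqref{eq:LLB} perturbed by $\sqrt{2\kappa\theta/3}$ times a space-time white noise. The martingale part of the total magnetization $\hat u_N(t,0)$ has quadratic variation exactly $2\kappa\theta t$, by \eqref{eq:bracket} below. Hence the thermal noise disappears only if $\theta\to0$, which is the Ginzburg criterion.
\end{remark}

\section{Uniform bounds for the auxiliary field}\label{sec:bounds}
From now on $N$ is large and $\ell=\log N$. Note that $\eps^{-1},\theta^{-1}\le N^3$. By \eqref{eq:J},
\begin{equation}\label{eq:sums}
\sum_{k\ne0}\frac1{\omega(k)}\le\frac C\eps,\qquad J_0\le \frac{C}{n\eps^d}\le C\theta,\qquad |T-\tfrac13|\le C(\eps\theta+\eps^2).
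\end{equation}
We identify symbols with Fourier multipliers. With the finite difference gradient $\nabla_N$ we put
\begin{gather*}
A=1+T\omega,\qquad\|z\|_A^2=\ip{z,Az},\qquad \cN(z)=\|z\|_A^2+\|z\|_4^4,\\
\|z\|_{1,p}=\|z\|_p+\|\nabla_Nz\|_p,\qquad\|F\|_{-1,p}=\|(1-\Delta_N)^{-1}F\|_{1,p}.
\end{gather*}
Summation by parts gives $|\ip{F,z}|\le\|F\|_{-1,p}\|z\|_{1,p'}$. The Fej\'er operator $P_M$ has the symbol $P_M(k)=\prod_i(1-|k_i|/2\pi M)_+$. It is an average of translations, and $\|z-P_Mz\|_2\le C\|z\|_A/M$. We call a real operator $B$ on $(\R^3)^\Lambda$ \emph{smoothing} if
\[
\widehat{Bz}(k)=\sum_{|k'-k|\le C}B_{kk'}\hat z(k')\qquad\text{with matrices }|B_{kk'}|\le C/[k].
\]

For $p\in\R^3$ let $\mu^p$ be the probability measure on $\mathbb S^2$ with density proportional to $e^{p\cdot s}$. For a function $\zeta$ on $\mathbb S^2$ we write $\bar\zeta(p)=\int\zeta\,d\mu^p$. Put
\[
U(p)=\frac{|p|^2}6-\log\frac{\sinh|p|}{|p|},\qquad W(y)=\eps^{-4}U(\eps y).
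\]
The mean of $\mu^p$ is $\bar\sigma(p)=p/3-U'(p)$. The properties of $U$ and $W$ that we use are listed in Lemma~\ref{lem:U}.

To a random spin configuration, whatever its law, we attach a field $\psi=\eps w$ as follows:
\begin{equation}\label{eq:HS}
\text{given $\sigma$, the field $\psi$ is Gaussian with mean $h/T$ and covariance $T^{-1}J_{x-y}\,\mathrm{Id}_{\R^3}$.}
\end{equation}
If $\sigma$ has law $\mu$, the joint density is proportional to $\exp\sum_x(\psi_x\cdot\sigma_x-\frac T2\psi_x\cdot(J^{-1}\psi)_x)$. In that case the spins are independent given $\psi$, with laws $\mu^{\psi_x}$, and $w$ has law $\pi_{m_0}$. Here
\[
\pi_m(dw)\propto e^{-\cH_m(w)/\theta}dw,\qquad
\cH_m(w)=\frac12\ip{w,(T\omega+m)w}+\int W(w),\qquad m_0=\frac{T-\frac13}{\eps^2}.
\]
We consider $|m|\le1/\eps$, a range that contains $m_0$. The measures $\pi_m$ are invariant under translations of $\Lambda$ and under $O(3)$. Gradients such as $\cH_m'$ refer to $\ip{\cdot,\cdot}$.

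A law $\nu$ of $w$ is \emph{tame} if $\nu(\eps\|w\|_\infty>5+s)\le e^{-\ell^3s^2}$ for all $s\geq1$. Under \eqref{eq:HS} we have $|h_x|/T\le4$, so \eqref{eq:sums} gives
\[
\nu(\eps\|w\|_\infty>4+s)\le Cn\,e^{-cs^2/\theta}.
\]
The same bound holds for $\pi_m$. Indeed, $\pi_m$ arises from the same construction with $J/T$ replaced by $(TJ^{-1}+\eps^2(m-m_0))^{-1}$. This operator lies between $0$ and $4J$, and by a Neumann series its norm for $\|\cdot\|_\infty$ is at most $4$. Thus all these laws are tame. So are the translates of $\pi_m$ by a test function, and so is $\pi_m$ conditioned on any event of probability at least $e^{-\ell^2}$.

The random variables below are bounded by $N^C$ times a polynomial in the supremum norms of tame fields. Events of probability $N^Ce^{-\ell^{3/2}}$ therefore contribute less than any power of $1/N$ to their expectations, and we discard such events when taking expectations.

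Let $X$ have law $\pi_m$. We write $F\prec b$ if
\[
\pi_m(|F|>\ell^{\,p}\,b)\le N^Ce^{-\ell^2}
\]
with an absolute exponent $p$, uniformly in $m$ and in parameters such as $x$, $k$ or $f$. Such bounds can be added, multiplied, and used simultaneously for $N^C$ values of a parameter.

By symmetry and convexity, $\E W''(X_x)=c_m\mathrm{Id}$ with $c_m\ge0$. Put
\begin{gather*}
V(y)=W(y)-\tfrac12c_m|y|^2,\\
\Xi(X)=\|X\|_{-1,\infty}+\|V''(X)\|_{-1,\infty}+\|V'''(X)\|_{-1,\infty}+\eps\|X\|_\infty .
\end{gather*}
The derivative $V^{(4)}(y)=U^{(4)}(\eps y)$ is bounded and has Lipschitz constant $C\eps$. Comparing the integral Taylor remainders of $V$ at $X$ and of $W$ at $0$, we get at every site
\begin{align}
V(X+Z)&=\sum_{i=0}^3\frac1{i!}V^{(i)}(X)Z^{i}+W(Z)+O(\eps|X||Z|^4),\label{eq:T0}\\
V'(X+Z)&=V'(X)+V''(X)Z+\tfrac12V'''(X)Z^2+W'(Z)+O(\eps|X||Z|^3),\label{eq:T1}
\end{align}
where $Z^i$ is the tensor power. Let
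\[
\mathcal C_m(X,Z)=\cH_m(X+Z)-\cH_m(X)-\ip{\cH_m'(X),Z}.
\]
From \eqref{eq:T0} and Lemma~\ref{lem:lattice},
\begin{equation}\label{eq:cost}
\Bigl|\mathcal C_m(X,Z)-\frac12\|Z\|_A^2-\frac{m+c_m-1}2\|Z\|_2^2-\int W(Z)\Bigr|\le C\,\Xi(X)\,\cN(Z).
\end{equation}
By Lemma~\ref{lem:transport}, every tame law $\nu$ of finite entropy is the law of $X+Z$ for some coupling in which $X$ has law $\pi_m$ and
\begin{equation}\label{eq:transport}
\E\,\mathcal C_m(X,Z)\le\theta\bigl(\Ent(\nu|\pi_m)+1\bigr).
\end{equation}

Since $W(y)\ge c|y|^4$ for $\eps|y|\le12$, we can fix $\eta_0>0$ such that
\begin{equation}\label{eq:above}
\mathcal C_m(X,Z)\ge\tfrac14\|Z\|_A^2\qquad\text{if }m+c_m\ge1,\quad\Xi(X)\le\eta_0,\quad\eps\|Z\|_\infty\le12 .
\end{equation}
We call $m\in[-1/\eps,1]$ \emph{good} if either $m=1$, or $m+c_m\ge1$ and $\pi_m(\Xi>\eta_0)\le e^{-\ell^{3/2}}$. The next three lemmas show that this property improves itself.

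\begin{lemma}\label{lem:conc}
Let $m$ be good and $r=\ell^2\sqrt\theta$. Let $F$ be continuous and real, with $|F(X)|\le bN^C(1+\|X\|_\infty)^C$. If
\[
\operatorname{osc}F(X):=\sup_{\|z\|_A\le r}|F(X+z)-F(X)|\prec b,
\]
then $F-\E F\prec b$.
\end{lemma}
\begin{proof}
Let $\pi_m(\Omega)\ge e^{-\ell^2}$, and apply \eqref{eq:transport} to $\nu=\pi_m(\cdot\,|\,\Omega)$, whose entropy is at most $\ell^2$. If $m=1$, then $\mathcal C_m\ge\frac12\|Z\|_A^2$ everywhere, because $W$ is convex. Otherwise \eqref{eq:above} applies outside an event that we may discard. In both cases $\E\|Z\|_A^2\le C\theta\ell^2$. Hence $X+Z\in\Omega$ and $\|Z\|_A\le r$ with probability at least $7/8$.

Let $F_0$ be a median of $F$, and choose $b'=\ell^pb$ with $\pi_m(\operatorname{osc}F>b')\le1/4$. With positive probability we have, in addition, $F(X)\le F_0$ and $\operatorname{osc}F(X)\le b'$. Thus $\Omega$ contains a point where $F\le F_0+b'$. It follows that $\pi_m(F>F_0+b')<e^{-\ell^2}$. The same argument applies to $-F$, and then $|\E F-F_0|\le2b'$.
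\end{proof}

For $j=1,2,3$ let $1/p_j=1-j/6$. We say that a field $F=(F_x(X))_{x\in\Lambda}$ has \emph{degree} $j$ if each of its components satisfies
\[
\ip{F,f}\prec\sqrt\theta\,\|f\|_{p_j}\qquad\text{for all deterministic }f:\Lambda\to\R .
\]

\begin{lemma}\label{lem:prod}
Let $F$ have degree $j\le2$ and let $B$ be smoothing. Then $\|F\|_{-1,\infty}\prec\sqrt\theta$, and for $0\le i\le3-j$,
\[
\sup_{\|z\|_A\le1}\bigl(|\ip{F\otimes z^i,f}|+|\ip{F\otimes z^i\otimes Bz,f}|\bigr)\prec\sqrt\theta\,\|f\|_{p_{i+j}} .
\]
\end{lemma}
\begin{proof}
Let $\Gamma$ be the kernel of $(1-\Delta_N)^{-1}$ or a component of its gradient, so that $\|\Gamma\|_{3/2}\le C\ell$ by Lemma~\ref{lem:lattice}. With $p=p_j\le3/2$ we have, simultaneously for all $y$,
\[
\Gamma*(fF)(y)=\ip{F,f\,\Gamma(y-\cdot)}\prec\sqrt\theta\,\bigl(|f|^p*|\Gamma|^p\bigr)^{1/p}(y).
\]
Young's inequality now gives
\[
\|fF\|_{-1,s}\prec\sqrt\theta\,\|f\|_q\qquad\text{for }\ \frac32\le s\le\infty,\quad\frac1q=\frac1p+\frac1s-\frac23 .
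\]
The first claim is the case $f=1$, $s=\infty$. For the second take $1/s=2/3-i/6$, so that $q=p_{i+j}$. By Lemma~\ref{lem:lattice}, $z^i$ and $z^i\otimes Bz$ are bounded in $\|\cdot\|_{1,s'}$.
\end{proof}

\begin{lemma}\label{lem:wick}
Let $m$ be good and let $B$ be smoothing. Then
\begin{gather}
\|X\|_\infty\prec\sqrt{\theta/\eps},\qquad\hat X(k)\prec\sqrt\theta/[k],\qquad\|BX\|_\infty\prec\sqrt\theta,\label{eq:lin}\\
\Xi(X)+|\widehat{V'(X)}(k)|+\|V''(X)\otimes BX\|_{-1,\infty}+\|V'''(X)\otimes BX\|_{-1,\infty}\prec\sqrt\theta .\label{eq:nonlin}
\end{gather}
\end{lemma}
\begin{proof}
Linear functionals of $X$ have mean zero. Lemmas~\ref{lem:conc} and~\ref{lem:lattice} therefore give \eqref{eq:lin}, and they show that $X$ has degree one. By Lemma~\ref{lem:prod} it remains to prove that $V^{(4-j)}(X)$ has degree $j$ for $j\le3$, and that $V^{(4-j)}(X)\otimes BX$ has degree $j$ for $j\le2$.

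We use induction on $j$ and the expansion
\begin{equation}\label{eq:Tj}
V^{(4-j)}(X+z)=\sum_{i=0}^{j-1}\frac1{i!}V^{(4-j+i)}(X)z^i+O(|z|^j).
\end{equation}
Pair it with $f$ and let $\|z\|_A\le r$. The terms with $i\ge1$ involve fields of degree $j-i$, so they are $\prec\sqrt\theta\|f\|_{p_j}$ by Lemma~\ref{lem:prod}. The remainder is at most $C\|f\|_{p_j}\|z\|_6^j\le Cr\|f\|_{p_j}$. Thus
\[
\operatorname{osc}\ip{V^{(4-j)}(X),f}\prec\sqrt\theta\,\|f\|_{p_j}.
\]
The fields $V'(X)$ and $V'''(X)$ have mean zero because they are odd, and $V''(X)$ has mean zero by the choice of $c_m$. Lemma~\ref{lem:conc} completes the induction.

For the second family multiply \eqref{eq:Tj} by $BX+Bz$. The terms of the sum that contain $Bz$ are covered by Lemma~\ref{lem:prod} and the first family. Those that contain $BX$ and have $i\geq1$ are covered by Lemma~\ref{lem:prod} and induction. In the remainder we use $\|BX+Bz\|_\infty\prec1$. So the oscillation satisfies the same bound, and only the means are left. The field $V''(X)\otimes BX$ is odd. Finally, $V'''(X)=U^{(4)}(0)X+O(\eps|X|^2)$, and distinct Fourier modes of $X$ are uncorrelated. Hence \eqref{eq:lin} gives
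\[
\bigl|\E\,V'''(X_x)\otimes(BX)_x\bigr|\le C\sum_k\frac{\E|\hat X(k)|^2}{[k]}+C\eps\,\E\|X\|_\infty^2\|BX\|_\infty\prec\theta,
\]
because $\sum_k[k]^{-3}\le C\ell$.
\end{proof}

We now lower $m$ until the effective mass $m+c_m$ equals one. This step produces the shift of the Curie temperature.

\begin{lemma}\label{lem:mass}
There is a good $m_*$ with $m_*+c_{m_*}=1$. Moreover, $\alpha:=m_0-m_*\to\frac a3-1$.
\end{lemma}
\begin{proof}
Let $m_*$ be the smallest number in $[-1/\eps,1]$ such that $m+c_m\ge1$ on $[m_*,1]$. Take a continuous $\chi:\R\to[0,1]$ that vanishes below $\eta_0/2$ and equals one above $\eta_0$. The function $q(m)=\int\chi(\Xi)\,d\pi_m$ is continuous. If $m\in[m_*,1]$ and $q(m)\le e^{-\ell^{3/2}}$, then $m$ is good. If $m$ is good, then \eqref{eq:nonlin} and \eqref{eq:Ginz} give $q(m)\le N^Ce^{-\ell^2}<e^{-\ell^{3/2}}$. Since $m=1$ is good, every $m\in[m_*,1]$ is good.

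Let $m=m_*$. By \eqref{eq:lin}, $c_{m_*}\le C\E|X_x|^2=o(1/\eps)$. Therefore $m_*>-1/\eps$, and $m_*+c_{m_*}=1$ by minimality.

Now $\cH_{m_*}'(X)=AX+V'(X)$. Integration by parts against the vector field $A^{-1}X$ gives
\[
\E\|X\|_2^2+\E\ip{V'(X),A^{-1}X}=3\theta\sum_k\frac1{A(k)} .
\]
By Lemma~\ref{lem:wick} the second term is $\prec\theta\sum_k[k]^{-3}$, so it tends to zero. Since $\frac13\operatorname{tr}W''(y)=|y|^2/27+O(\eps^2|y|^4)$ and $\eps^2\|X\|_\infty^4\prec\theta^2$, we obtain
\[
c_{m_*}=\frac\theta9\sum_k\frac1{A(k)}+o(1)=\frac\theta3\sum_{k\ne0}\frac1{\omega(k)}+o(1).
\]
The last step uses $\sum_k[k]^{-4}\le C$ and \eqref{eq:sums}. On the other hand, \eqref{eq:Tc} says that $m_0=aT_c-\frac\theta3\sum_{k\ne0}1/\omega(k)$. Thus $\alpha=m_0+c_{m_*}-1\to\frac a3-1$.
\end{proof}

In the rest of the paper $X$, $V$ and $\Xi$ refer to $m=m_*$. We have $\cH_{m_0}=\cH_{m_*}+\frac\alpha2\|\cdot\|_2^2$. Define
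\[
\cF(z)=\frac12\ip{z,(A+\alpha)z}+\int W(z),\qquad
b_N=\frac\alpha2\E\|X\|_2^2+\theta\log\E e^{-\alpha\|X\|_2^2/2\theta}.
\]
Jensen's inequality gives $b_N\ge0$. By Lemma~\ref{lem:mass}, $\cF(3\phi)\to3\cE(\phi)$, uniformly on bounded sets of test functions of bounded degree.

\begin{lemma}\label{lem:split}
Let $\sigma$ have a law $\rho$ of finite entropy, and let $w$ be given by \eqref{eq:HS}. On an extension of the probability space, $w=X+Z$, where $X$ has law $\pi_{m_*}$ and
\begin{equation}\label{eq:Z}
\E\cN(Z)\le C\bigl(1+\theta\Ent(\rho|\mu)\bigr).
\end{equation}
For fixed $L$ and $k$, uniformly over laws with $\theta\Ent(\rho|\mu)\le L$,
\begin{gather}
\E\cF(Z)+b_N\le\theta\Ent(\rho|\mu)+o(1),\label{eq:F}\\
\E|\hat Z(k)-3\hat u_N(k)|^4+\E|\hat w(k)-3\hat u_N(k)|^4\to0 .\label{eq:modes}
\end{gather}
\end{lemma}
\begin{proof}
For every tame $\nu$,
\begin{equation}\label{eq:change}
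\theta\Ent(\nu|\pi_{m_0})=\theta\Ent(\nu|\pi_{m_*})+\frac\alpha2\Bigl(\int\|w\|_2^2\,d\nu-\E\|X\|_2^2\Bigr)+b_N .
\end{equation}
Let $\nu$ be the law of $w$. A Markov kernel does not increase relative entropy, so $\Ent(\nu|\pi_{m_0})\le\Ent(\rho|\mu)$. Take the coupling \eqref{eq:transport} with $m=m_*$. By \eqref{eq:cost}, \eqref{eq:nonlin} and $|\ip{X,Z}|\le C\,\Xi(X)\|Z\|_A$,
\[
\E\cF(Z)+b_N\le\theta\Ent(\rho|\mu)+o(1)\bigl(1+\E\cN(Z)\bigr).
\]
When $\eps\|Z\|_\infty\le12$ we have $\cF(Z)\ge c\cN(Z)-C$. This proves \eqref{eq:Z} and \eqref{eq:F}.

By \eqref{eq:HS}, $\hat w(k)$ equals $(3+o(1))\hat u_N(k)$ plus a centred Gaussian variable of variance $O(\theta\eps^2)$. Since $\hat X(k)\prec\sqrt\theta$ and $|\hat Z(k)|^4\le\cN(Z)$, we obtain \eqref{eq:modes}.
\end{proof}

In particular, \eqref{eq:ent} bounds the fourth moment of each $\hat u_N(k)$, so it implies tightness at a fixed time.

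\begin{lemma}\label{lem:gamma}
If $u_N$ converges in law to $u$ under $\rho_N$, then
\begin{equation}\label{eq:liminf}
\liminf_{N\to\infty}\theta\Ent(\rho_N|\mu)\ge3\,\E\bigl[\cE(u)-\min\cE\bigr].
\end{equation}
For every $u_0\in\mH^1$ there are laws $\rho_N$ under which $u_N\to u_0$ in probability and $\theta\Ent(\rho_N|\mu)\to3(\cE(u_0)-\min\cE)$.
\end{lemma}
\begin{proof}
We may assume \eqref{eq:ent}. Convexity of $W$ and of $\|\cdot\|_A^2$ gives $\cF(Z)\ge\cF(P_MZ)-C\cN(Z)/M$. By \eqref{eq:modes}, $\cF(P_MZ)$ converges in law to $3\cE(P_Mu)$. Its negative part is at most $C\|Z\|_2^2$, which is uniformly integrable. Fatou's lemma, first in $N$ and then in $M$, yields
\begin{equation}\label{eq:fatou}
\liminf_{N\to\infty}\E\cF(Z)\ge3\,\E\cE(u).
\end{equation}
Taking $\rho_N=\mu$ along subsequences and using \eqref{eq:F}, we find $\limsup b_N\le-3\min\cE$.

Next let $\nu$ be the law of $X+3\phi$ for a test function $\phi$. Since $\E\cH_{m_*}'(X)=0$, we have $\theta\Ent(\nu|\pi_{m_*})=\E\,\mathcal C_{m_*}(X,3\phi)$. By \eqref{eq:cost} and \eqref{eq:change},
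\begin{equation}\label{eq:shift}
0\le\theta\Ent(\nu|\pi_{m_0})=3\cE(\phi)+b_N+o(1).
\end{equation}
Choosing for $\phi$ a constant minimizer of $\cE$, we conclude that $b_N\to-3\min\cE$. Now \eqref{eq:liminf} follows from \eqref{eq:F} and \eqref{eq:fatou}.

For the second claim, sample $w$ from $\nu$, and then sample independent spins with laws $\mu^{\eps w_x}$. Their law $\rho_N$ satisfies $\Ent(\rho_N|\mu)\le\Ent(\nu|\pi_{m_0})$. Given $w$, the variance of $\hat u_N(k)$ is at most $1/(n\eps^2)\to0$, and the mean of $\sigma_x/\eps$ is $w_x/3+O(\eps|w_x|^2)$. Hence $u_N\to\phi$ in probability by \eqref{eq:lin}. Together with \eqref{eq:shift} and \eqref{eq:liminf}, this settles the case $u_0=\phi$. The general case follows by density in $\mH^1$ and a diagonal argument.
\end{proof}

\section{Convergence to a weak solution}\label{sec:conv}
We first compute the mean drift of $Y_\phi=\ip{u_N,\phi}=\eps^{-1}\ip{\sigma,\phi}$. In Lemmas~\ref{lem:site}--\ref{lem:prec} the spins have an arbitrary law $\rho=f\mu$ such that
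\[
\theta\Ent(\rho|\mu)\le L,\qquad
\cI=\cI(\rho):=\frac{\theta}{\eps^2}\sum_x\int|\nabla_x\sqrt f|^2\,d\mu<\infty,
\]
and $\psi=\eps w=\eps(X+Z)$ is as in Lemma~\ref{lem:split}. The constants $C$ may depend on $L$ and $\phi$, but not on $M$. The terms $o(1)$ tend to zero as $N\to\infty$ for fixed $L,\phi,M$, uniformly in $\rho$.

\begin{lemma}\label{lem:site}
Let $\zeta$ be a bounded function on $\mathbb S^2$, and let $G=G(w)$ be a field with $\|G\|_\infty\le N^C(1+\|w\|_\infty)$. Then
\begin{equation}\label{eq:site}
\eps^{-3}\bigl|\E\ip{\zeta(\sigma)-\bar\zeta(\psi),G}\bigr|\le C_\zeta\bigl(\cI\,\E\|G\|_2^2\bigr)^{1/2}+o(1).
\end{equation}
If $G=\phi$, or if $G=Bw$ with $B$ smoothing and of trace zero, then with an absolute constant $C_0$,
\begin{equation}\label{eq:force}
\bigl|\E\ip{(A+\alpha)w+V'(w),G}\bigr|\le C_0\bigl(\cI\,\E\|G\|_2^2\bigr)^{1/2}+o(1).
\end{equation}
\end{lemma}
\begin{proof}
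For $|p|\le6$ the density of $\mu^p$ is bounded above and below, so $\mu^p$ satisfies a Poincar\'e inequality with an absolute constant. Regard $f$ as a function of $\sigma_x$, and write $f-s^2=(\sqrt f-s)(\sqrt f+s)$ with $s=\int\sqrt f\,d\mu^p$. This gives
\[
\Bigl|\int f\,(\zeta-\bar\zeta(p))\,d\mu^p\Bigr|\le C_\zeta\Bigl(\int f\,d\mu^p\Bigr)^{1/2}\Bigl(\int|\nabla_x\sqrt f|^2d\mu^p\Bigr)^{1/2}.
\]
Take $p=\psi_x$, multiply by $|G_x|$, and integrate over $\psi$ and the other spins in equilibrium. The event $|\psi_x|>6$ may be discarded. Averaging over $x$ and using the Cauchy--Schwarz inequality, we get \eqref{eq:site}, because $n^{-1}\sum_x\int|\nabla_x\sqrt f|^2d\mu=\eps^6\cI$.

Next, $(A+\alpha)w+V'(w)=\cH_{m_0}'(w)=\eps^{-3}(TJ^{-1}\psi-\bar\sigma(\psi))$. Both choices of $G$ have zero divergence in $w$. Gaussian integration by parts, given $\sigma$, therefore shows that $\E\ip{TJ^{-1}\psi-\sigma,G}=0$. Hence
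\begin{equation}\label{eq:ibp}
\E\ip{\cH_{m_0}'(w),G}=\eps^{-3}\,\E\ip{\sigma-\bar\sigma(\psi),G},
\end{equation}
and \eqref{eq:force} follows from \eqref{eq:site}.
\end{proof}

\begin{lemma}\label{lem:damp}
There holds
\begin{align}
|\E\cR^0_\phi(P_Mu_N)|&\le C_0\cI^{1/2}\|\phi\|_2+CM^{-1}+o(1),\label{eq:H2}\\
\Bigl|\E\Bigl[\frac1{2\eps^2}\cS Y_\phi-\cR^0_\phi(P_Mu_N)\Bigr]\Bigr|&\le CM^{-1}+o(1)\,(1+\cI^{1/2}).\label{eq:damp}
\end{align}
\end{lemma}
\begin{proof}
By \eqref{eq:T1}, Lemma~\ref{lem:wick}, \eqref{eq:Z} and Lemma~\ref{lem:U},
\[
\E\ip{\cH_{m_0}'(w),\phi}=\E\ip{Z,(A+\alpha)\phi}+\tfrac1{45}\E\ip{|Z|^2Z,\phi}+o(1).
\]
Replacing $Z$ by $P_MZ$ costs at most $C\,\E\|Z-P_MZ\|_2(1+\|Z\|_4^2)\le C/M$. By \eqref{eq:modes} we may then replace $P_MZ$ by $3P_Mu_N$. Since $3(A(k)+\alpha)\to|k|^2+a$ and $27/45=3/5$,
\begin{equation}\label{eq:R0}
\E\ip{\cH_{m_0}'(w),\phi}=-\E\cR^0_\phi(P_Mu_N)+O(M^{-1})+o(1).
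\end{equation}
With \eqref{eq:force} this proves \eqref{eq:H2}.

Let $\zeta(s)=\mathrm{Id}-s\otimes s$. Then $\cS\sigma_x=-2\sigma_x+\zeta(\sigma_x)h_x/T$, which has the same expectation as $-2\sigma_x+\zeta(\sigma_x)\psi_x$. Integration by parts on the sphere gives $-2\bar\sigma(p)+\bar\zeta(p)p=0$. Therefore
\[
\frac1{2\eps^2}\E\,\cS Y_\phi=-\eps^{-3}\E\ip{\sigma-\bar\sigma(\psi),\phi}+\tfrac12\eps^{-3}\E\ip{(\zeta(\sigma)-\bar\zeta(\psi))\psi,\phi}.
\]
The first term is computed in \eqref{eq:ibp} and \eqref{eq:R0}. The second is $o(1)(1+\cI^{1/2})$ by \eqref{eq:site}, since $\E\|\psi\|_2^2\to0$ by \eqref{eq:lin} and \eqref{eq:Z}.
\end{proof}

\begin{lemma}\label{lem:prec}
There holds
\[
\bigl|\E\bigl[\eps^{-3}\mathcal AY_\phi-\cR^1_\phi(P_Mu_N)\bigr]\bigr|\le\bigl(CM^{-1/4}+o(1)\bigr)(1+\cI^{1/2}).
\]
\end{lemma}
\begin{proof}
The three components of $\psi$ are independent given $\sigma$. Hence the conditional mean of $(J^{-1}\psi)\times\psi$ is $T^{-2}\sigma\times h$. Also $(J^{-1}\psi)\times\psi=\eps^4T^{-1}(Aw)\times w$. With the antisymmetric operator $\Phi z=z\times\phi$ we obtain the exact identity
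\[
\eps^{-3}\E\,\mathcal AY_\phi=T\,\E\,\mathcal J(w),\qquad
\mathcal J(w):=\ip{Aw,\Phi w}=\tfrac12\ip{w,(A\Phi-\Phi A)w}.
\]
By \eqref{eq:modes}, $T\,\E\mathcal J(P_Mw)=\E\cR^1_\phi(P_Mu_N)+o(1)$. It remains to estimate $\mathcal J(w)-\mathcal J(P_Mw)$.

Define $B$ by its Fourier blocks
\[
B_{kk'}=\bigl(1-P_M(k)P_M(k')\bigr)\frac{A(k)-A(k')}{A(k)+A(k')}\,\Phi_{kk'} .
\]
This operator is real and symmetric, and its trace is zero. By \eqref{eq:J}, $|B_{kk'}|\le C/(M+|k|)$. Thus $B$ is smoothing, $\|Bz\|_2\le C\|z\|_2/M$ and $\|Bz\|_6\le C\|z\|_2$. By interpolation,
\begin{equation}\label{eq:B4}
\|Bz\|_4\le CM^{-1/4}\|z\|_2 .
\end{equation}
By construction,
\begin{align*}
\mathcal J(w)-\mathcal J(P_Mw)&=\tfrac12\ip{w,(AB+BA)w}\\
&=\ip{(A+\alpha)w+V'(w),Bw}-\ip{\alpha w+V'(w),Bw}.
\end{align*}
Since $\E\|Bw\|_2^2\le CM^{-2}+o(1)$, the first term is controlled by \eqref{eq:force}.

In the second term we insert $w=X+Z$ and \eqref{eq:T1}. By Lemmas~\ref{lem:wick} and~\ref{lem:lattice}, each of the following quantities is at most $o(1)(1+\cN(Z))$, outside an event that we may discard. Here $i=1,2$.
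\begin{align*}
|\ip{X,BZ}|+|\ip{Z,BX}|+|\ip{W'(Z),BX}|&\le C\|BX\|_\infty(1+\|Z\|_4^3),\\
|\ip{V'(X),BZ}|&\le C\max_k|\widehat{V'(X)}(k)|\,\|Z\|_A,\\
|\ip{V^{(i+1)}(X)Z^i,BX}|&\le C\|V^{(i+1)}(X)\otimes BX\|_{-1,\infty}\|Z^i\|_{1,1},\\
|\ip{V^{(i+1)}(X)Z^i,BZ}|&\le C\,\Xi(X)\|Z^i\otimes BZ\|_{1,1},\\
\textstyle\int\eps|X||Z|^3|Bw|&\le C\,\Xi(X)\|Z\|_4^3(\|BX\|_\infty+\|Z\|_4).
\end{align*}
Consequently
\[
\E\ip{\alpha w+V'(w),Bw}=\E\ip{\alpha X+V'(X),BX}+\E\ip{\alpha Z+W'(Z),BZ}+o(1).
\]
The term in $Z$ is $O(M^{-1/4})$ by \eqref{eq:B4} and \eqref{eq:Z}. The term in $X$ vanishes. Indeed, $Bz=\sum_{j=1}^3(B_jz)\times e_j$, where $(e_j)$ is the standard basis and the $B_j$ are scalar operators. Thus this term equals
\[
\sum_je_j\cdot\E\int(\alpha X+V'(X))\times B_jX .
\]
Each expectation is a vector fixed by $SO(3)$, so it is zero.
\end{proof}

We now pass from expectations to paths. Let $\cM$ be the martingale part of $\sigma/\eps$. For bounded deterministic $g$ put $\cM_t(g)=\int_0^t\ip{g(s),d\cM_s}$. Then
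\begin{align}
Y_\phi(t)&=Y_\phi(0)+\int_0^t\cL Y_\phi\,ds+\cM_t(\phi),\label{eq:dynkin}\\
[\cM(g),\cM(\tilde g)]_t&=\kappa\theta\int_0^t\ip{g\times\sigma,\tilde g\times\sigma}\,ds .\label{eq:bracket}
\end{align}
A \emph{step function} is a piecewise constant map from $[0,t_0]$ to the test functions. We call events $\Omega_N$ \emph{$L$-rare} if $\limsup\theta\log\PP_\mu(\Omega_N)\le-L$. A finite union of $L$-rare events is $L$-rare. By \eqref{eq:entineq}, for such events and for any path laws $\Q_N$,
\begin{equation}\label{eq:rare}
\limsup\Q_N(\Omega_N)\le L^{-1}\limsup\theta\Ent(\Q_N|\PP_\mu).
\end{equation}

\begin{lemma}\label{lem:rare}
Fix $L,M,\eta>0$ and $t\in[0,t_0]$. Let $\phi$ be a test function and $\varphi$ a step function. Let each of $g,\tilde g$ be a step function or a continuous function on $[0,t_0]\times D$. The following inequalities hold outside $L$-rare events:
\begin{gather}
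|\ip{u_N(t),\phi}|\le C_L\|\phi\|_{\mH^{-1}}+\eta,\label{eq:r1}\\
\Bigl|\int_0^{t_0}\cR^0_{\varphi(s)}(P_Mu_N)\,ds\Bigr|\le C_L\|\varphi\|_{L^2(0,t_0;\mL^2)}+C_{L,\varphi}M^{-1}+\eta,\label{eq:r2}\\
\Bigl|\int_0^t\bigl(\cL Y_\phi-\cR_\phi(P_Mu_N)\bigr)ds\Bigr|\le C_{L,\phi}M^{-1/4}+\eta,\label{eq:r3}\\
\Bigl|\int_{t_1}^{t_2}\cL Y_\phi\,ds\Bigr|\le C_{L,\phi}(t_2-t_1)^{1/2}\quad\text{for all }0\le t_1<t_2\le t_0,\label{eq:r4}\\
\Bigl|\theta^{-1}[\cM(g),\cM(\tilde g)]_t-\frac{2\kappa}3\int_0^t\ip{g,\tilde g}\,ds\Bigr|\le\eta .\label{eq:r5}
\end{gather}
\end{lemma}
\begin{proof}
Suppose that a real random variable $\xi$ satisfies $|\E_\Q\xi|\le b$ for all $\Q$ with $\theta\Ent(\Q|\PP_\mu)\le L$. Then
\begin{equation}\label{eq:cond}
\PP_\mu(|\xi|>b)\le2e^{-L/\theta},
\end{equation}
since otherwise we could take for $\Q$ the law $\PP_\mu$ conditioned on $\{\xi>b\}$ or on $\{\xi<-b\}$. It is therefore enough to bound expectations under such a $\Q$.

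The one-time marginals of $\Q$, and their averages over time, have entropy at most $L/\theta$ relative to $\mu$. So \eqref{eq:r1} follows from \eqref{eq:Z} and \eqref{eq:modes}. If $\rho_i$ are the averaged marginals over disjoint intervals of lengths $\delta_i$, Lemma~\ref{lem:DV} gives $\sum_i\delta_i\cI(\rho_i)\le2L/\kappa$. Applying \eqref{eq:H2} to the $\rho_i$ and using the Cauchy--Schwarz inequality, we get \eqref{eq:r2}. In the same way \eqref{eq:damp} and Lemma~\ref{lem:prec} give \eqref{eq:r3}.

With $M=1$ these two estimates show that $|\E\cL Y_\phi|\le C(1+\cI^{1/2})$. Hence \eqref{eq:r4} fails for any one pair $t_1,t_2$ with probability at most $2e^{-L/\theta}$. Since $|\cL Y_\phi|\le N^C$, it suffices to consider the pairs in a grid of polynomial size. The union bound is harmless because $\theta\ell\to0$.

Finally, for $\zeta(s)=\mathrm{Id}-s\otimes s$ we have $\bar\zeta(p)=\frac23\mathrm{Id}+O(|p|)$. So \eqref{eq:site}, \eqref{eq:bracket} and \eqref{eq:cond} give \eqref{eq:r5} for step functions. Continuous functions are uniform limits of step functions.
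\end{proof}

\begin{lemma}\label{lem:compact}
Let $\theta\Ent(\Q_N|\PP_\mu)$ be bounded and let $g$ be smooth. Assume that for every test function $\phi$,
\begin{equation}\label{eq:mart}
\sup_{t\le t_0}\Bigl|\cM_t(\phi)-\int_0^t\ip{g,\phi}\,ds\Bigr|\to0\quad\text{in $\Q_N$-probability.}
\end{equation}
Then the laws of $u_N$ under $\Q_N$ are tight, and every limit point is concentrated on weak solutions with force $g$.
\end{lemma}
\begin{proof}
Tightness of each Fourier coefficient follows from \eqref{eq:dynkin}, \eqref{eq:r1}, \eqref{eq:r4}, \eqref{eq:mart} and \eqref{eq:rare}, because $L$ is arbitrary. Let $u$ be a limit in law.

The inequalities \eqref{eq:r1} and \eqref{eq:r2} define closed subsets of $\cX$. By \eqref{eq:rare}, any finite family of them holds for $u$ with probability at least $1-C/L$. The same is then true of any countable family. We take dense sets of $t,\phi,\varphi$, all $M$, and a sequence $\eta\to0$. On the resulting event \eqref{eq:r1} gives $\sup_t\|u(t)\|_{\mH^1}\le C_L$. The functionals $\cR^0_\phi$ and $\cR^1_\phi$ are continuous on $\mH^1$ and bounded on its bounded sets. Letting $M\to\infty$ in \eqref{eq:r2}, we find that
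\[
\Delta u-(a+\tfrac35|u|^2)u\in L^2(0,t_0;\mL^2).
\]
Since $\mH^1\subset\mL^6$, it follows that $u\in L^2(0,t_0;\mH^2)$. As $L$ is arbitrary, $u$ has the required regularity almost surely.

Consider the difference of the two sides of \eqref{eq:weak}, with $\cR_\phi(P_Mu)$ in place of $\cR_\phi(u)$. It is a continuous function on $\cX$. By \eqref{eq:dynkin}, \eqref{eq:r3}, \eqref{eq:mart} and \eqref{eq:rare}, its value at $u$ tends to zero in probability as $M\to\infty$. Dominated convergence gives \eqref{eq:weak} almost surely for each $t$ and $\phi$. By continuity in $t$ and linearity in $\phi$, it holds for all of them at once.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
\underline{Proof of (a):} We have $\Ent(\PP_{\rho_N}|\PP_\mu)=\Ent(\rho_N|\mu)$. By \eqref{eq:bracket} and Doob's inequality, \eqref{eq:mart} holds with $g=0$. So Lemma~\ref{lem:compact} applies.

\underline{Proof of (b):} This is contained in Lemma~\ref{lem:gamma}.

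\underline{Proof of (c):} By (a) and Lemma~\ref{lem:unique}, the only limit point is the Dirac mass at $v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ld}]
\underline{Proof of (a):} Tightness was noted after Lemma~\ref{lem:split}. By \eqref{eq:liminf} with $\rho_N=\mu$, every limit minimizes $\cE$ almost surely. The minimizers are the constants in the statement.

\underline{Proof of (b):} For bounded $\varphi$ let
\[
\mathcal Z(\varphi)=\exp\Bigl(\frac1\theta\cM_{t_0}(\varphi)-\frac1{2\theta^2}[\cM(\varphi)]_{t_0}\Bigr).
\]
Its conditional mean given $\sigma(0)$ is one.

For the lower bound, take the laws $\rho_N$ of Lemma~\ref{lem:gamma} with $u_0=v(0)$. Let $\varphi=3g/(2\kappa)$ and $\Q_N=\mathcal Z(\varphi)\PP_{\rho_N}$. By Girsanov's theorem,
\[
\theta\Ent(\Q_N|\PP_\mu)=\theta\Ent(\rho_N|\mu)+\frac1{2\theta}\E_{\Q_N}[\cM(\varphi)]_{t_0}.
\]
This is bounded by \eqref{eq:bracket}. By \eqref{eq:r5} and \eqref{eq:rare} it therefore tends to $I(v)$. Under $\Q_N$ the process $\cM(\phi)-\theta^{-1}[\cM(\phi),\cM(\varphi)]$ is a martingale with bracket $O(\theta)$. The subtracted term is uniformly Lipschitz in time, so \eqref{eq:r5} gives \eqref{eq:mart}. By Lemmas~\ref{lem:compact} and~\ref{lem:unique}, $u_N\to v$ in $\Q_N$-probability. Now \eqref{eq:entineq} shows that for each $\delta>0$,
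\[
\liminf_{N\to\infty}\theta\log\PP_\mu\bigl(\operatorname{dist}_\cX(u_N,v)<\delta\bigr)\ge-I(v).
\]

For the upper bound, denote the double limit with $\limsup$ by $-I'$. It is finite by what we have just proved. A diagonal argument gives, along a subsequence, events $\Omega_N$ such that $\theta\log\PP_\mu(\Omega_N)\to-I'$ and $u_N\to v$ uniformly on $\Omega_N$. Put $\Q_N=\PP_\mu(\cdot\,|\,\Omega_N)$, so that $\theta\Ent(\Q_N|\PP_\mu)\to I'$. Fix a step function $\varphi$. By \eqref{eq:dynkin}, \eqref{eq:r3}, \eqref{eq:r5} and \eqref{eq:rare},
\[
\theta\log\mathcal Z(\varphi)\to\int_0^{t_0}\Bigl(\ip{g,\varphi}-\frac\kappa3\|\varphi\|_{\mL^2}^2\Bigr)dt
\]
in $\Q_N$-probability. After removing from $\Omega_N$ a part of conditional probability $o(1)$, we may assume that this convergence is uniform. Let $\rho_N$ be the initial law of $\Q_N$. The entropy of $\Q_N$ relative to the probability measure $\mathcal Z(\varphi)\PP_{\rho_N}$ is nonnegative, that is,
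\[
\Ent(\Q_N|\PP_\mu)\ge\Ent(\rho_N|\mu)+\E_{\Q_N}\log\mathcal Z(\varphi).
\]
We multiply by $\theta$, use \eqref{eq:liminf}, and then let $\varphi\to3g/(2\kappa)$ in $L^2(0,t_0;\mL^2)$. This gives $I'\ge I(v)$.
\end{proof}

\section{Appendix}
\begin{lemma}\label{lem:lattice}
Let $B$ be smoothing. The following bounds hold uniformly in $N$.
\begin{enumerate}
\item[(i)] The kernel $\Gamma$ of $(1-\Delta_N)^{-1}$ satisfies $\|\Gamma\|_{1,3/2}\le C\ell$.
\item[(ii)] $\|z\|_6\le C\|z\|_{1,2}\le C\|z\|_A$ and $\|z\|_\infty\le C\eps^{-1/2}\|z\|_A$.
\item[(iii)] $\|Bz\|_{1,2}\le C\|z\|_2$ and $\sum_k|\widehat{Bz}(k)|+\|Bz\|_\infty+\|Bz\|_{1,6}\le C\|z\|_A$.
\item[(iv)] A product $\Pi$ of two or three factors from $\{z,Bz\}$ satisfies $\|\Pi\|_{1,1}\le C\cN(z)$.
\item[(v)] If $\|z\|_A\le1$, $0\le i\le2$ and $1/q=1/3+i/6$, then $\|z^i\|_{1,q}+\|z^i\otimes Bz\|_{1,q}\le C$.
\end{enumerate}
\end{lemma}
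\begin{proof}
Part (i) follows from the standard lattice Green function bound $|\Gamma(x)|+|\nabla_N\Gamma(x)|\le C(|x|+1/N)^{1-d}$. The first bound in (ii) is the discrete Sobolev inequality for $d\le3$. The others follow from $A(k)\ge c[k]^2$ and $\sum_k1/A(k)\le C/\eps$. For (iii), Parseval's identity gives the first bound and also $\sum_k[k]^4|\widehat{Bz}(k)|^2\le C\|z\|_A^2$. We combine this with $\sum_k[k]^{-4}\le C$ and the Sobolev inequality. Parts (iv) and (v) follow from the discrete Leibniz rule and H\"older's inequality. For three factors in (iv) the bound obtained is $C\|z\|_{1,2}\|z\|_4^2$.
\end{proof}

\begin{lemma}\label{lem:U}
The function $U$ is smooth, even and convex, and its derivatives of order at least two are bounded. Moreover, $W(y)\ge c|y|^4$ for $\eps|y|\le12$, and for $0\le j\le4$ and $i=1,2$,
\[
|W^{(j)}(y)|\le C|y|^{4-j},\qquad\bigl|W^{(j)}(y)-\bigl(\tfrac1{180}|y|^4\bigr)^{(j)}\bigr|\le C\eps^i|y|^{4-j+i}.
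\]
\end{lemma}
\begin{proof}
The derivatives of $\log(\sinh|p|/|p|)$ are the cumulants of $\mu^p$, so they are bounded. The second radial derivative of $U$ is $\frac13-s^{-2}+\sinh^{-2}s$, where $s=|p|$. It is positive for $s>0$, because $(1-s^2/3)\sinh^2s\le(1-s^2/3)_+\,s^2e^{s^2/3}<s^2$. Hence $U$ is convex, and positive away from the origin. The rest follows from $U(p)=|p|^4/180+O(|p|^6)$ and Taylor's formula.
\end{proof}

\begin{lemma}\label{lem:transport}\cite[Proposition 1]{CE}
Let $\pi\propto e^{-\Psi}dx$ be a probability measure on a Euclidean space, where $\Psi$ is locally Lipschitz and $\int(|x|^2+|\nabla\Psi|^2)\,d\pi<\infty$. Convexity of $\Psi$ is not assumed. For every absolutely continuous probability measure $\nu$,
\[
\inf\E\bigl[\Psi(X')-\Psi(X)-\nabla\Psi(X)\cdot(X'-X)\bigr]\le\Ent(\nu|\pi),
\]
where the infimum runs over all couplings of $X\sim\pi$ and $X'\sim\nu$.
\end{lemma}

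We also use the entropy inequality $\E_\Q\xi\le\Ent(\Q|\PP)+\log\E_\PP e^\xi$ and its consequence \cite[Appendix 1]{KL}
\begin{equation}\label{eq:entineq}
\Q(\Omega)\log\frac1{\PP(\Omega)}\le\Ent(\Q|\PP)+\log2 .
\end{equation}

\begin{lemma}\label{lem:DV}
Let $\rho_i$ be the averages of the one-time marginals of a path law $\Q$ over finitely many disjoint intervals $K_i\subset[0,t_0]$. Then
\[
\frac\kappa2\sum_i|K_i|\,\cI(\rho_i)\le\theta\Ent(\Q|\PP_\mu).
\]
\end{lemma}
\begin{proof}
For smooth positive functions $F_i$ of the spins put $\Psi_i=-\frac\kappa2\eps^{-2}\cS F_i/F_i$. Since $\mathcal A$ is antisymmetric, every smooth $G$ satisfies
\[
\int G(\cL+\Psi_i)G\,d\mu=-\frac\kappa{2\eps^2}\sum_x\int F_i^2|\nabla_x(G/F_i)|^2d\mu\le0 .
\]
Thus $\cL+\Psi_i$ generates contractions of $L^2(\mu)$, and the Feynman--Kac formula gives $\E_{\PP_\mu}\exp\sum_i\int_{K_i}\Psi_i\,dt\le1$. By the entropy inequality, $\sum_i|K_i|\int\Psi_i\,d\rho_i\le\Ent(\Q|\PP_\mu)$. It remains to use the formula of Donsker and Varadhan \cite{DV}: for $\rho=f\mu$,
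\[
\sup_{F>0}\int\frac{-\cS F}F\,d\rho=\sum_x\int|\nabla_x\sqrt f|^2d\mu .\qedhere
\]
\end{proof}

The last lemma is the usual energy argument for uniqueness; compare \cite{BGL,LST}.

\begin{lemma}\label{lem:unique}
Let $u,v$ be weak solutions with the same force and the same initial value. If $d\le2$, or if $v\in L^4(0,t_0;\mH^2)$, then $u=v$.
\end{lemma}
\begin{proof}
The difference $e=u-v$ has $\partial_te\in L^2(0,t_0;\mH^{-1})$, so we may test its equation with $e$. The cubic term is monotone and $(u\times\nabla e)\cdot\nabla e=0$. Hence
\[
\frac12\frac d{dt}\|e\|_{\mL^2}^2+\kappa\|\nabla e\|_{\mL^2}^2\le\kappa|a|\,\|e\|_{\mL^2}^2+\gamma\,|\ip{e\times\nabla v,\nabla e}|.
\]
The last term is at most $C\|\nabla v\|_{\mL^q}\|e\|_{\mL^2}^{1/2}\|e\|_{\mH^1}^{3/2}$, with $q=6$ if $d=3$ and $q=4$ if $d\le2$. In both cases $\|\nabla v\|_{\mL^q}^4$ is integrable in time; for $d\le2$ it is bounded by $C\|v\|_{\mH^1}^2\|v\|_{\mH^2}^2$. The inequalities of Young and Gronwall give $e=0$.
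\end{proof}

\end{document}
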